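# Non-isotopic symplectic forms on surface bundles and ball quotients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the space of symplectic forms cohomologous to a given one has infinitely many components on every aspherical symplectic surface bundle, on its finite quotients, and on every compact ball quotient with a form taming the complex structure. This gives examples of Kodaira dimension 1 and 2, including products of curves and fake projective planes.

## 1. Introduction

For a closed 4-manifold $X$ and $a\in H^2(X;\mathbb R)$, let $\mathcal S_a$ be the space of symplectic forms in the class $a$. McDuff and Salamon asked whether $\mathcal S_a$ can be disconnected [MS, Problem 2(a)]. The best previous results known to me are these.

* Lin, Wu, Xie and Zhang [LWXZ, Theorem 1.5] proved that $\pi_0\mathcal S_a$ is infinite for $S^2$-bundles over surfaces of positive genus, when $a^2>0$.
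* Lou and Zhang [LZ] proved the same for $T^4$. They also found two components on free affine quotients of $T^4$ by groups of odd order, including a bielliptic surface. Their method uses the translation symmetry of the torus.
* For forms that are standard near the boundary, Wang [Wan] found infinitely many components on $S^1\times D^3$, and Kang, Park and Taniguchi [KPT] proved disconnectedness on $D^4$.

The closed examples all have Kodaira dimension $-\infty$ or $0$. We prove the following.

**Theorem 1.1.** *Let $(X,\omega)$ be a closed connected symplectic 4-manifold satisfying one of the following conditions.*

**(A)** *Some finite cover of $X$ is a smooth bundle whose base and fibre are closed surfaces of positive genus, and the pullback of $\omega$ is nondegenerate on the fibres.*

**(B)** *$X$ is a quotient of the unit ball in $\mathbb C^2$ by a torsion-free cocompact lattice in $PU(2,1)$, and $\omega$ tames the complex structure.*

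*Then there is a subgroup $\mathcal A\cong\mathbb Z^\infty$ of $\operatorname{Diff}(X)$, consisting of diffeomorphisms homotopic to the identity, such that no nontrivial element of $\mathcal A$ is isotopic to a symplectomorphism, even through homeomorphisms. The forms $f^*\omega$, $f\in\mathcal A$, lie in pairwise distinct components of $\mathcal S_{[\omega]}$.*

There is no restriction on the monodromy in (A).

**Corollary 1.2.** *The space $\mathcal S_a$ has infinitely many components in each of the following cases.*

1. *$a$ is a Kähler class on a product of two curves of positive genus, a Kodaira fibration, a compact ball quotient, or a finite unramified quotient of one of these. This includes all bielliptic and Beauville surfaces.*
2. *$a$ is a nonzero class on a fake projective plane. Here the forms cannot be joined by any path of symplectic forms.*
3. *$X=S^1\times Y$ for a closed connected oriented 3-manifold $Y$, and $\mathcal S_a\ne\emptyset$.*

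To my knowledge these are the first examples of positive Kodaira dimension with disconnected $\mathcal S_a$. Together with [LWXZ], they show that infinitely many components occur in every Kodaira dimension. Case (A) recovers the infinitude of $\pi_0\mathcal S_a$ for $T^4$, though not the finer injectivity statements of [LZ]. We prove nothing about simply connected manifolds.

**Method and credit.** We use integer invariants $W_n$ of homeomorphisms of $S^1\times\mathbb R^3$. They are elementary variants of Watanabe's theta invariant [Wat] and of the linking invariants of Budney and Gabai [BG1, BG2]. Our diffeomorphisms are modelled on theirs, and the computation in §3 follows the cut-and-paste idea of [KT]. We give that computation in full.

The new results are two vanishing theorems for symplectomorphisms, in §4 and §5. The first uses a parametrized form of [LWXZ, Proposition 7.2]. The second rests on an estimate for holomorphic spheres in a ruled surface containing a cyclic cover of $X$. Both use the following theorem [McD, LM]; see also [We].

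**Theorem R.** *Let $Z$ be an $S^2$-bundle over a closed oriented surface of positive genus, $\Omega$ a symplectic form on $Z$, and $J$ an $\Omega$-tame almost complex structure. Orient the fibre class to have positive area. Then the $J$-holomorphic spheres in this class are embedded and are the fibres of a smooth fibration of $Z$. The fibration varies smoothly in smooth families of $(\Omega,J)$.*

## 2. The invariant

Let $R,R'$ be disjoint, cooriented, properly embedded submanifolds of codimension 3 in a manifold $Y$. Let $N$ be an oriented 5-manifold, and let $\Phi:N\to Y$ be a continuous map for which the preimages of $R,R'$ are compact. After a small perturbation near them, the preimages are disjoint closed oriented surfaces. If both are null-homologous, let $\operatorname{lk}(\Phi)$ be their linking number. We use two standard facts.

**(L1)** The number $\operatorname{lk}(\Phi)$ is unchanged by a homotopy for which the preimages in $N\times[0,1]$ are compact. Indeed, these preimages are disjoint cobordisms.

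**(L2)** Suppose $\Phi$ is smooth, and $\mu,\mu'$ are disjointly supported Thom forms of $R,R'$ whose pullbacks have compact support. Then, up to a universal sign, $\operatorname{lk}(\Phi)=\int_N\xi\wedge\Phi^*\mu'$ for any $\xi$ with $d\xi=\Phi^*\mu$.

Write $\mathbb R^4=\mathbb R\times\mathbb R^3$. Let $T$ be translation by $e=(1,0)$, and put $V=\mathbb R^4/T=S^1\times\mathbb R^3$. Let $\mathcal G$ be the group of homeomorphisms of $\mathbb R^4$ that commute with $T$ and are the identity outside $\mathbb R\times(\text{some ball})$. We identify these with compactly supported homeomorphisms of $V$. Isotopies in $\mathcal G$ are required to have a common compact support in $V$.

Fix $n\ge3$ and a unit vector $v\in\mathbb R^3$. For $f\in\mathcal G$ define
$$\Phi_f:V\times(0,\infty)\to\mathbb R^4\setminus\{e,ne\},\qquad \Phi_f(x,s)=f(x+sv)-f(x).$$
It avoids $ke$ because $f(x)+ke=f(x+ke)$ and $f$ is injective. For $k=1,n$, let $R_k=\{ke-\sigma v:\sigma>0\}$. Orient this ray outwards and coorient it using the orientation of $\mathbb R^4$.

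The preimage of $R_k$ is compact. Indeed, $\Phi_f=sv+O(1)$, we have $\Phi_f=sv$ unless $x$ or $x+sv$ lies in the support of $f$, and $\Phi_f\to0$ uniformly as $s\to0$. Since $H_2(V)=0$, we may define
$$W_n(f)=\operatorname{lk}(\Phi_f)\in\mathbb Z .$$

**Lemma 2.1.** *The number $W_n(f)$ is independent of $v$ and invariant under isotopy. It is unchanged if $(e,ne)$ is replaced by $(-e,-ne)$ in its definition.*

*Proof.* The first assertion follows from (L1). For the second, write $\Phi_f^v$ to record $v$. Then $\Phi_f^{-v}(x+sv,s)=-\Phi_f^v(x,s)$. Both $(x,s)\mapsto(x+sv,s)$ and $-\mathrm{id}_{\mathbb R^4}$ preserve orientation. ∎

## 3. Realization

**Proposition 3.1.** *The invariant $W_n$ is a homomorphism on the diffeomorphisms in $\mathcal G$. For each ball $D\subset\mathbb R^3$ and each $m\ge3$, there is a diffeomorphism $f_m$ supported in $S^1\times D$ such that $W_n(f_m)\neq0$ if and only if $n=m$.*

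In this section coefficients are real, and $k,l$ range over $\{0,1,n\}$.

### 3.1. A triple integral

Compactify $V$ to $S^1\times S^3$ and put $C=(S^1\times S^3)\times\mathbb R^4$. For $x\in V$, regard $(x,w)\in C$ as the pair $(x,y)\in(\mathbb R^4\times\mathbb R^4)/T$ with $y=x+w$. For diffeomorphisms $f,f'\in\mathcal G$, the map $f\times f'$ extends by the identity to a diffeomorphism of $C$. It changes $w$ by a bounded amount.

Fix a narrow convex cone about $v$. A form has *type 0* if, on its support, $w$ stays within bounded distance of this cone. It has *type 1*, or equivalently *type $n$*, if $w\cdot v$ is bounded above on its support. Types are preserved by $f\times f'$. On the support of a product of forms of types 0 and 1, $w$ is bounded.

Let $H^*_k$ denote the cohomology of forms of type $k$. Integration along lines parallel to $v$ shows that $H_k^*(C)=0$. Hence, for a compact subpolyhedron $E\subset C$,
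$$H^j_k(C\setminus E)\cong H^{j+1}(C,C\setminus E)\cong H_{7-j}(E).\tag{1}$$

Choose closed 3-forms $\mu_k$ on $\mathbb R^4\setminus\{ke\}$ with integral 1 around $ke$, whose supports have disjoint closures. Take $\mu_1,\mu_n$ to be Thom forms of $R_1,R_n$ supported in $\{w\cdot v<0\}$. Take $\mu_0$ to be the radial pullback of a form on $S^3$ concentrated near $v$. We regard $\mu_k$ as a form on $C\setminus\Delta_k$, where $\Delta_k=\{w=ke\}$.

Put $F=f\times f$ and let $C_F=C\times[0,1]/(p,1)\sim(Fp,0)$. Let $E_k\supset\Delta_k$ be disjoint $F$-invariant compact subpolyhedra with $H_5(E_k)=0$. Write $\hat E_k\subset C_F$ for their mapping tori.

An *$E$-system* is a triple of closed 3-forms $\Omega_k$ of type $k$ on $C_F\setminus\hat E_k$ such that:

* $\Omega_k$ vanishes near $\hat E_l$ for $l\ne k$;
* its restriction to $t=0$ represents $[\mu_k]\in H^3_k(C\setminus E_k)$.

The product of the three forms is smooth and compactly supported on $C_F$.

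**Lemma 3.2.** *For every $E$-system, $\int_{C_F}\Omega_0\wedge\Omega_1\wedge\Omega_n=\pm W_n(f)$, with a universal sign.*

*Proof.* **Exchange.** By (1), $H^2_k(C\setminus E_k)=0$. By the Wang sequence, two choices of $\Omega_k$ therefore differ by $d\kappa$, with $\kappa$ of type $k$. The product of $\kappa$ with the other two forms is smooth and compactly supported. By Stokes' theorem, all $E$-systems give the same integral.

**Evaluation for $E=\Delta$.** By (1), $F^*\mu_k-\mu_k=d\eta_k$ with $\eta_k$ of type $k$. For $l\ne k$, the form $\eta_k$ is closed near $\Delta_l$. Since $H^2(\Delta_l)=0$, we can make it vanish there. Put
$$\Omega_k=\mu_k+d(\lambda_k(t)\eta_k),\tag{2}$$
where $\lambda_n,\lambda_1,\lambda_0$ increase from 0 to 1 on three consecutive intervals, in that order.

The first and third intervals contribute nothing, because $\mu_0\wedge\mu_1=0$ and $F^*(\mu_1\wedge\mu_n)=0$. So the integral is $\pm\int_C\mu_0\wedge\eta_1\wedge F^*\mu_n$. Up to sign this is an average, over unit vectors $u$ near $v$, of the integral of $\eta_1\wedge F^*\mu_n$ over $\{w\in\mathbb R_{>0}u\}$. On that set $d\eta_1=F^*\mu_1$. By (L2) and (L1), each of these integrals is $\pm W_n(f)$.

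**Shrinking.** Let $\Omega'_k$ be an $E$-system. Off $\hat E_k$, write $\Omega_k'=\Omega_k+d\kappa_k$ with $\Omega_k$ as in (2). Replace it by $\Omega_k+d(\chi_k\kappa_k)$, where $\chi_k$ vanishes near $\hat E_k$ and equals 1 outside a small neighbourhood on which the other two forms vanish. This gives a $\Delta$-system with the same product. ∎

Concatenate the system (2) for $f$ with the pullback by $F$ of the system (2) for $f'$. Lemma 3.2 gives $W_n(f'f)=W_n(f)+W_n(f')$.

### 3.2. A diffeomorphism of a handlebody

Let $H=(S^2\times D^2)\natural(S^2\times D^2)\natural(S^1\times D^3)$.

**Lemma 3.3.** *There are a diffeomorphism $h$ of $H$, equal to the identity near $\partial H$, and closed forms $\tilde\alpha_1,\tilde\alpha_2,\tilde\alpha_3$ of degrees $2,2,1$ on its mapping torus $H_h$, with the following properties. Near $t=0$ and near $\partial H\times S^1$, they are pullbacks of closed forms $\alpha_i$ on $H$ whose classes are dual to the three cores. Moreover,*
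$$\int_{H_h}\tilde\alpha_1\wedge\tilde\alpha_2\wedge\tilde\alpha_3\ne0.$$

*Proof.* Write $H$ as the complement in $H'=(S^2\times D^2)\natural(S^1\times D^3)$ of a tubular neighbourhood $\nu=D^3\times I$ of a boundary-parallel arc. The first core is the meridian $\partial D^3$. Let $\alpha_2,\alpha_3$ be Thom forms of the cocores of $H'$, with disjoint supports missing $\nu$.

Let $\sigma\in\pi_2(H')$ be the core sphere minus its translate by a generator of $\pi_1(H')$. Then $\int_\sigma\alpha_2=0$. If $\psi$ is a primitive of the pullback of $\alpha_3$ to the sphere, then $\int_\sigma\psi\,\alpha_2=\pm1$.

By general position, $\sigma$ is swept out by a loop of embedded arcs based at the core of $\nu$. Traversed twice, this loop lifts to a loop of framed arcs, since $\pi_1SO(3)=\mathbb Z/2$. Isotopy extension gives an isotopy $\phi_t$ of $H'$, fixed near the boundary, with $\phi_0=\mathrm{id}$ and $\phi_1=\mathrm{id}$ near $\nu$. Put $h=\phi_1|_H$.

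For $i=2,3$, let $A_i$ be the pullback of $\alpha_i$ by $(x,t)\mapsto\phi_t(x)$. Near $\nu\times[0,1]=D^3\times I^2$ we can write $A_i=d\psi_i$, with $\psi_i$ vanishing near $D^3\times\partial I^2$. For $i=2$ this uses $\int_\sigma\alpha_2=0$. Put $\tilde\alpha_i=A_i-d(\chi\psi_i)$, where the cutoff $\chi$ equals 1 near $\nu$. These forms have the required boundary behaviour. Since $A_2\wedge A_3=0$,
$$\tilde\alpha_2\wedge\tilde\alpha_3=-d\Xi,\qquad \Xi=\chi\psi_2\wedge A_3+\chi\psi_3\tilde\alpha_2 .$$
Near $D^3\times I^2$, the form $\Xi=\psi_2\wedge A_3$ is closed, and $\int_{I^2}\Xi=\int_{I^2}\psi_3A_2=\pm2$.

Next, we claim that $\varepsilon=h^*\alpha_1-\alpha_1$ has a primitive with compact support in $\operatorname{int}H$. The form $h^*\alpha_2-\alpha_2$ has one, obtained by integrating $\tilde\alpha_2$ over $t$. So $\int h^*(\alpha_1\wedge\alpha_2)=\int\alpha_1\wedge\alpha_2$ gives $\int\varepsilon\wedge\alpha_2=0$. Also $\int\varepsilon^2=0$, because $H$ embeds in $\mathbb R^4$. So $\int(\alpha_1+\varepsilon)^2=\int\alpha_1^2$ gives $\int\varepsilon\wedge\alpha_1=0$. The claim follows from Poincaré duality.

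Write $\varepsilon=d\gamma$ and put $\tilde\alpha_1=\alpha_1+d(\lambda(t)\gamma)$, where $\lambda$ increases from 0 to 1. By Stokes' theorem, the triple integral is $\pm\int_{\partial D^3\times I^2}\alpha_1\wedge\Xi=\pm2$. ∎

### 3.3. Triple linking

Consider a link in $\mathbb R^4$ consisting of two 2-spheres and a circle, with zero linking numbers. For each component, choose a closed form on its complement that represents its Alexander dual and vanishes near the other two components. Require the three forms to have types $0,1,n$, defined using the coordinate of $\mathbb R^4$ in place of $w$. Forms with bounded support are allowed.

The integral of their product is the *triple linking number*. The exchange argument of Lemma 3.2 shows that it is well defined up to sign. The shrinking argument shows that we may also use forms defined only outside disjoint handlebodies containing the components, provided each vanishes near the other two handlebodies.

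If one component lies in a ball missing the other two, this number is zero. To see this, support its form in the ball and make the other forms vanish there.

The Borromean link in $\mathbb R\times\mathbb R\times\mathbb R^2$ is
$$L_1=\{x=0,\ \tfrac{y^2}4+|z|^2=1\},\quad L_2=\{y=0,\ \tfrac{|z|^2}4+x^2=1\},\quad L_3=\{z=0,\ \tfrac{x^2}4+y^2=1\}.$$
With indices modulo 3, the flat disc bounded by $L_i$ misses $L_{i+1}$. So the linking numbers vanish. Take the Thom form of this disc, and make it vanish near $L_{i-1}$ by subtracting an exact form supported close to $L_{i-1}$. The form for $L_{i+1}$ vanishes there. So only the transverse triple point of the discs at the origin contributes, and the triple linking number is $\pm1$.

### 3.4. Proof of Proposition 3.1

Place a Borromean link in a small ball in $S^1\times D$, and lift the ball to $Q\subset\mathbb R^4$. Join the components by a tree and thicken. This embeds $H$ in $S^1\times D$. Choose the tree so that a lift $H_0\subset\mathbb R^4$ has cores $L_1$, $T^{-1}L_2$ and $T^{-m}L_3$. Put $H_j=T^jH_0$, and let $f=f_m$ be $h$ extended by the identity.

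Let $E_k=\Delta_k\cup(H_0\times H_k)\subset C$. These sets are disjoint and invariant under both $F_1=f\times\mathrm{id}$ and $F_2=\mathrm{id}\times f$. By Mayer–Vietoris, $H_5(E_k)=0$, and $H^3(E_l)$ injects into $H^3(\Delta_l)\oplus H^3(H_0\times H_l)$.

For $k\ne l$, the form $\mu_k$ vanishes on $\Delta_l$. Its periods on $H_0\times H_l$ are linking numbers between cores of $H_k$ and $H_l$, which are zero. So $\mu_k$ is cohomologous in type $k$ to a form $\omega_k$ on $C\setminus E_k$ that vanishes near the other two $E_l$.

Apply the Künneth formula on $H_0\times(\mathbb R^4\setminus H_k)$, with these support conditions in the second factor:
$$\omega_k=p_k+\sum_i\alpha_i\wedge u_{k,i}+d\kappa_k .$$
Here $p_k$ and $u_{k,i}$ are closed forms in $y$, and $u_{k,i}$ is Alexander dual, up to sign, to the $i$th core of $H_k$. The forms $p_k,u_{k,i},\kappa_k$ have type $k$ and vanish for $y$ near $H_l$, $l\neq k$.

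For $x\in H_0$ and $t\in[0,1]$, put
$$\Omega^{(1)}_k=p_k+\sum_i\tilde\alpha_i\wedge u_{k,i}+d\big((1-\lambda(t))\kappa_k+\lambda(t)F_1^*\kappa_k\big).$$
Elsewhere put $\Omega_k^{(1)}=\omega_k$. This closed form interpolates from $\omega_k$ to $F_1^*\omega_k$. Exchanging the roles of $x$ and $y$ gives forms $\Omega_k^{(2)}$ interpolating from $\omega_k$ to $F_2^*\omega_k$.

The concatenation of $\Omega^{(1)}_k$ and $F_1^*\Omega^{(2)}_k$ is an $E$-system. Hence $\pm W_n(f)=I_1+I_2$, where $I_r=\int\Omega^{(r)}_0\wedge\Omega^{(r)}_1\wedge\Omega^{(r)}_n$.

The integrand of $I_1$ vanishes wherever all three forms are pulled back from $C$. So $I_1$ is an integral over $H_h\times\mathbb R^4$. Stokes' theorem removes the exact terms; the boundary terms vanish because they are 8-forms pulled back from $\partial H\times\mathbb R^4$. Counting degrees gives
$$I_1=\sum\pm\int_{H_h}\tilde\alpha_i\wedge\tilde\alpha_{i'}\wedge\tilde\alpha_{i''}\ \cdot\int_{\mathbb R^4}u_{0,i}\wedge u_{1,i'}\wedge u_{n,i''},$$
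where exactly one of $i,i',i''$ equals 3.

The last factor is the triple linking number of three cores, one from each of $H_0,H_1,H_n$. It vanishes unless all three lie in one ball $T^jQ$. That requires $\{-j,1-j,n-j\}=\{0,1,m\}$, so $j=0$ and $n=m$. In that case exactly one term survives, and it is nonzero by §3.2 and §3.3.

The same formula computes $I_2$ from $H_0,H_{-1},H_{-n}$, with the types reflected. Since $n\ge3$, the set $\{0,-1,-n\}$ is not a translate of $\{0,1,m\}$. Thus $I_2=0$. ∎

For an orientation-preserving embedding $\iota:S^1\times D^3\to X$ and a diffeomorphism $f$ supported in the interior of $S^1\times D^3$, write $\iota_*f$ for its extension to $X$. It is homotopic to the identity, by the straight-line homotopy in $\mathbb R\times D^3$.

## 4. Surface bundles

### 4.1. Symplectomorphisms are isotopic to the identity along leaves

Let $X\to B$ be a bundle with fibres $\Sigma_b$, where base and fibre have positive genus and $\omega$ is nondegenerate on the fibres. Orient the fibres by $\omega$ and $X$ by $\omega^2$; this orients $B$.

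Let $\pi=\pi_1X$, and let $\pi_\Sigma\subset\pi$ be the normal subgroup of the fibre. The universal cover $\tilde X$ is contractible. It is foliated by planes covering the fibres, which we call *leaves*.

**Proposition 4.1.** *Let $\varphi$ be a symplectomorphism of $\tilde X$ commuting with $\pi$. Then $\varphi$ is joined to the identity by a path $F_t$ of continuous $\pi$-equivariant maps, each injective on every leaf.*

*Proof.* Choose a metric of constant curvature on $B$ and a connection on $X\to B$. Parallel transport along geodesics gives covering maps
$$c_b:\Sigma_b\times T_bB\to X$$
corresponding to $\pi_\Sigma$. Since $\varphi$ commutes with $\pi$, it induces symplectic embeddings
$$\varphi_b:\Sigma_b\to(\Sigma_b\times T_bB,\ c_b^*\omega).$$
They depend smoothly on $b$ and are homotopic to the zero section. By compactness, their images lie in $\{|\xi|<R\}$ for one $R$, where $\xi\in T_bB$.

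We compactify using Thurston's construction [Th]. The radial homotopy formula gives $c_b^*\omega=\omega|_{\Sigma_b}+d\lambda_b$, smoothly in $b$. Let $S_b=T_bB\cup\{\infty\}$. Choose a smooth family of 2-forms $\sigma_b$ on $S_b$, zero on $\{|\xi|\le R\}$ and positive elsewhere. Let $\chi(|\xi|)\in[0,1]$ equal 1 for $|\xi|\le R+1$ and 0 for $|\xi|\ge R+2$. On $Z_b=\Sigma_b\times S_b$, put
$$\Omega_b=\omega|_{\Sigma_b}+d(\chi\lambda_b)+K\sigma_b .$$

On each slice $\Sigma_b\times\{\xi\}$ this is a convex combination of positive area forms. Hence the coefficient of $K$ in $\Omega_b^2$ is nonnegative, and it is strictly positive on $\{|\xi|\ge R+1\}$. The constant term is positive on $\{|\xi|\le R+1\}$. So all $\Omega_b$ are symplectic for large $K$.

The surfaces $C_{b,0}=\Sigma_b\times\{0\}$ and $C_{b,1}=\varphi_b(\Sigma_b)$ are symplectic. Both miss the symplectic surface $D_b=\Sigma_b\times\{\infty\}$. Choose a smooth family of compatible almost complex structures $J_{b,t}$, $t\in[0,1]$, such that $D_b$ is always holomorphic and $C_{b,t}$ is holomorphic for $t=0,1$. This is possible because the pointwise spaces of choices are contractible.

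By Theorem R and positivity of intersections, each $J_{b,t}$-sphere in the fibre class meets $D_b$ once, transversely. For $t=0,1$ it also meets $C_{b,t}$ once, transversely. Projection along the spheres gives maps
$$q_{b,t}:Z_b\setminus D_b\to D_b=\Sigma_b .$$
Together they form a smooth bundle over $X\times[0,1]$ with fibre $\mathbb R^2$. The surfaces $C_{b,0}$ and $C_{b,1}$ form a section over $X\times\{0,1\}$. Extend it to a smooth section $s_{b,t}$.

The embeddings $s_{b,t}\circ q_{b,1}\circ\varphi_b$ join $\varphi_b$ to a diffeomorphism onto the zero section. Compose them with $c_b$ to obtain a homotopy of maps $X\to X$, and lift this homotopy starting from $\varphi$. On each leaf, the lifted maps are $\pi_\Sigma$-equivariant lifts of injective maps, so they are injective.

The resulting path ends at a map taking each leaf diffeomorphically to itself. Such a map is a section of a bundle over $B$ whose fibre is the group of $\pi_\Sigma$-equivariant diffeomorphisms of a leaf. This group is $\operatorname{Diff}_0(\Sigma)$ in genus at least 2, and the universal cover of $\operatorname{Diff}_0(T^2)$ in genus 1. Both are contractible [EE]. So the section is homotopic to the identity section. ∎

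### 4.2. Vanishing of the invariant

**Proposition 4.2.** *In case (A) there is an embedding $\iota:S^1\times D^3\to X$ with the following property. If $\iota_*f$ is topologically isotopic to a symplectomorphism, then $W_n(f)=0$ for all $n\ge3$.*

*Proof.* A finite cover of a bundle as in §4.1 is again such a bundle. So we may choose the fibred cover $X'\to X$ to be regular, and use the notation of §4.1 for $X'$.

Let $g\in\pi_\Sigma$ be represented by an essential simple closed curve. It is not a proper power in $\pi$, because $\pi/\pi_\Sigma$ is torsion-free. Choose $\iota$ with core representing $g$. Its preimage in $X'$ is a finite union of copies of $S^1\times D^3$. Their cores represent images of $g$ under automorphisms of $\pi$, so none is a proper power.

Call their lifts to $\tilde X$ *tubes*. Let $\tilde f$ act by $f$ on every tube and by the identity elsewhere. By hypothesis, $\tilde f$ is joined through $\pi$-equivariant homeomorphisms to a symplectomorphism $\varphi$. Fix a path $F_t$ from Proposition 4.1.

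**Step 1: principal tubes.** Let $\mathcal Z$ be the centralizer of $g$ in $\pi$. Roots in $\pi_\Sigma$ are unique, so $\mathcal Z$ is also the centralizer of $g^k$ for every $k\neq0$.

Suppose $g^k$, with $k\neq 0$, preserves a tube with stabilizer $\langle c\rangle$. Then $c\in\pi_\Sigma$, and $c,g$ lie in a common cyclic group. Neither is a proper power, so $c=g^{\pm1}$. Call such a tube *principal*. Each copy of $S^1\times D^3$ in $X'$ gives at most two $\mathcal Z$-orbits of principal tubes, one for each sign. The total number $N$ of these orbits is therefore finite and positive.

Choose a smooth family of flat or hyperbolic metrics on the fibres. Arrange that it is constant, in a trivialization, over each of finitely many disjoint discs $U_i\subset B$, one for each core freely homotopic to $g^{\pm1}$. Extend it to a metric on $X'$, and let $d$ be the distance on $\tilde X$.

Each leaf has positively oriented Fermi coordinates $(z,r)$ about a $g$-invariant geodesic. Scale $z$ so that $g(z,r)=(z+1,r)$. The unit field $\partial_r$ is a smooth $\mathcal Z$-invariant vector field on $\tilde X$. Let $\gamma_s$ be its flow.

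Homotopic links of circles in a 4-manifold are isotopic. So we may isotope each core homotopic to $g^{\pm1}$ to a simple closed geodesic over the centre of its disc $U_i$. We may also assume that its tubular coordinates consist of rescaled Fermi coordinates and coordinates on $U_i$. The latter may rotate once along the core, which realizes both framings. These changes alter $\tilde f$ only by a $\pi$-equivariant isotopy.

In the coordinates of each principal tube, $g$ now acts as $T^{\pm1}$, and $\partial_r$ is a constant vector in $\mathbb R^3$.

**Step 2: a global linking problem.** From now on $k\in\{1,n\}$. Define
$$\mathcal Y=\{(x,y)\in\tilde X^2:y\ne gx,\ y\ne g^nx\}/\mathcal Z,\qquad \mathcal R_k=\{(x,\gamma_{-\sigma}g^kx):\sigma>0\}/\mathcal Z .$$
The $\mathcal R_k$ are disjoint, properly embedded submanifolds of codimension 3. Coorient them as in §2. Put $\mathcal D=(\tilde X/\mathcal Z)\times[0,\infty)$ and
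$$P:\mathcal D\to\mathcal Y,\qquad P(x,s)=(x,\gamma_sx).$$
The map $P$ misses both $\mathcal R_k$. For a $\mathcal Z$-equivariant map $A$ of $\tilde X$, write $A\cdot P=(A\times A)\circ P$.

Let $\varrho(x,y)=\min_kd(g^kx,y)$. We claim that $\varrho\circ P$ is proper. The points $g^kx$ and $\gamma_sx$ lie in one leaf, at leaf distance at least $s$. By cocompactness, a bound on their ambient distance bounds their leaf distance. It therefore bounds both $s$ and $d(x,g^kx)$.

Write $x=\beta x_0$, with $\beta\in\pi$ and $x_0$ in a fixed compact set. A bound on $d(x,g^kx)$ leaves finitely many possibilities for $\beta^{-1}g^k\beta$, and hence for the coset $\mathcal Z\beta$. This proves the claim.

**Step 3: removing the other tubes.** Let $h_{t,u}$ be $(1-t)\,\mathrm{id}+tf$ on principal tubes, $(1-u)\,\mathrm{id}+uf$ on the other tubes, and the identity elsewhere. These maps are $\mathcal Z$-equivariant.

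By conjugating with a dilation, we may isotope $f$ to have support in $S^1\times D^3_\epsilon$ for any small $\epsilon$. The displacement of $h_{t,u}$ is bounded by a constant $C_0$ independent of $\epsilon$.

Since $F_t$ is equivariant and injective on leaves, $F_t\cdot P$ takes values in $\mathcal Y$ for all $t$.

Consider the pairs $(x,y)$ such that, for some $k$, the points $g^kx$ and $y$ lie on the core of the same nonprincipal tube. They form a closed, locally finite union of surfaces in the 8-manifold $\tilde X^2$. By Step 1 this set misses the diagonal.

As $5+2<8$, a small compactly supported perturbation $P'$ of $P$, equal to $P$ near $s=0$, misses this set on the compact region $\{\varrho\circ P'\le2C_0\}$. Take the perturbation so small that all $F_t\cdot P'$ still lie in $\mathcal Y$.

Now choose $\epsilon<1/2$ so small that, for pairs coming from this compact region, $g^kx$ and $y$ never lie in the same nonprincipal tube of radius $\epsilon$. Then $h_{1,u}\cdot P'$ lies in $\mathcal Y$ for all $u$. Indeed, $h_{1,u}$ can identify two distinct points only if they lie in one such tube at distance at most $2C_0$.

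Concatenate the paths
$$\mathrm{id}\ \leadsto\ \varphi\ \leadsto\ \tilde f=h_{1,1}\ \leadsto\ h_{1,0}.$$
We obtain a path $A_t$ of $\mathcal Z$-equivariant maps with uniformly bounded displacement, such that every $A_t\cdot P'$ lies in $\mathcal Y$.

**Step 4: control at infinity.** Since $\tilde X$ is contractible, there is a continuous $\pi$-equivariant choice of paths $m(x,y,\cdot)$ from $x$ to $y$, constant when $x=y$. The maps
$$K_{t,\lambda}(x)=m(h_{t,0}x,\,A_tx,\,\lambda)$$
have displacement at most some constant $C_1$. Choose a compactly supported function $\lambda:\mathcal D\to[0,1]$ equal to 1 on $\{\varrho\circ P'\le2C_1\}$. Then
$$(p,t)\longmapsto(K_{t,\lambda(p)}\cdot P')(p)$$
takes values in $\mathcal Y$. Where $\lambda=1$ this follows from Step 3. Elsewhere the relevant points are too far apart to collide.

Add the small homotopies between $P$ and $P'$ at both ends. We obtain a homotopy in $\mathcal Y$ from $P$ to $h_{1,0}\cdot P$. It maps $\{s=0\}$ into the diagonal, which misses the $\mathcal R_k$. Outside a compact subset of $\mathcal D$, it agrees with $h_{t,0}\cdot P$ up to reparametrization of $t$.

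Suppose that $(h_{t,0}x,h_{t,0}y)\in\mathcal R_k$, with $y=\gamma_sx$. Then one of $x,y$ lies in a principal tube of radius $\epsilon$. So all four points lie over one lift of some $U_i$, where $r$ can be chosen as a single function. We have
$$r(x)\le r(y),\qquad r(h_{t,0}y)<r(h_{t,0}x).$$
The principal tubes over this lifted disc occupy disjoint intervals of $r$, and $h_{t,0}$ preserves each tube. So $r(x)$ and $r(y)$ lie in the interval of a single tube of radius $\epsilon$. Hence $x$ and $y$ both lie in the concentric tube of radius $2\epsilon<1$.

This confines $(x,s)$ to a compact set. Therefore (L1) applies to our homotopy and gives $\operatorname{lk}(h_{1,0}\cdot P)=0$.

It also shows that the preimages of the $\mathcal R_k$ under $h_{1,0}\cdot P$ lie in $N$ disjoint open subsets of $\mathcal D$, one for each orbit of principal tubes. Each subset is homotopy equivalent to a circle, so the preimages bound there. In each subset, the linking problem is exactly that of §2, with $(e,ne)$ or $(-e,-ne)$. By Lemma 2.1, each contributes $W_n(f)$. Thus $N\,W_n(f)=0$. ∎

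## 5. Ball quotients

### 5.1. Coordinates

Let $X=\Gamma\backslash\mathbb B$, with complex structure $J_0$. Choose $1\ne g\in\Gamma$ that is not a proper power. It is loxodromic and generates the stabilizer of its axis.

In the Siegel domain $\{\operatorname{Re}z>|u|^2\}$, we may write $g(z,u)=(e^\ell z,e^{\ell/2+i\theta}u)$ with $\ell>0$. Put $\zeta=\log z$ and $w=ue^{-\zeta/2}$. Then
$$\mathbb B=\{|\operatorname{Im}\zeta|<\tfrac\pi2,\ \delta>0\},\qquad\delta=\cos(\operatorname{Im}\zeta)-|w|^2,\qquad g(\zeta,w)=(\zeta+\ell,e^{i\theta}w).$$
In these coordinates $\mathbb B$ is convex. Up to scale, its Bergman form is
$$dd^c(-\log\delta)=\frac{dd^c(-\delta)}{\delta}+\frac{d\delta\wedge d^c\delta}{\delta^2}.$$

Direct computation gives two facts. The complex Hessian of $-\log\delta$ has determinant $1/(4\delta^3)$. The form $dd^c(-\delta)+d\delta\wedge d^c\delta$ is uniformly positive on $\overline{\mathbb B}$. Write $\|\cdot\|$ for Bergman norms and $|\cdot|$ for Euclidean norms. For tangent vectors $\xi$, these facts give
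$$|\xi|\le C\sqrt\delta\,\|\xi\|,\qquad\|d\log\delta\|\le C,\qquad\|d\zeta\wedge dw\|\le C\delta^{3/2}.\tag{3}$$
They also show that $\rho=e^{-\delta}$ is uniformly strictly plurisubharmonic on a uniform Euclidean neighbourhood of $\mathbb B$.

The coordinates $(\operatorname{Re}\zeta/\ell,\ \operatorname{Im}\zeta,\ e^{-i\theta\operatorname{Re}\zeta/\ell}w)$ identify $\mathbb C^2$ with $\mathbb R\times\mathbb R^3$, and $g$ with $T$.

A homeomorphism $\varphi$ of $\mathbb B$ commuting with $\Gamma$ has bounded Bergman displacement. By (3), its Euclidean displacement is $O(\sqrt\delta)$. So it extends by the identity to an element $\hat\varphi\in\mathcal G$. Equivariant isotopies extend in the same way.

The next lemma adapts the compactification idea used for real hyperbolic manifolds in [BG2].

**Lemma 5.1.** *There is an embedding $\iota:S^1\times D^3\to X$ such that the natural lift $\varphi$ of $\iota_*f$ satisfies $W_n(\hat\varphi)=W_n(f)$.*

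*Proof.* Choose $\iota$ with core representing $g$. Exactly one lifted tube is $g$-invariant, and it gives an embedding $S^1\times D^3\to V$. Choose the framing of $\iota$ so that this embedding is isotopic to the standard one. The part of $\hat\varphi$ supported in this tube is then isotopic to $f$.

Every other tube lies within a uniform Bergman distance of a geodesic whose endpoints are not fixed by $g$. Its closure in $\mathbb C^2$ is the two-point compactification of $\mathbb R\times D^3$. This is a closed 4-ball, and $\hat\varphi$ fixes its boundary.

For each $\eta>0$, only finitely many $\langle g\rangle$-orbits of tubes have Euclidean diameter at least $\eta$. Indeed, such a tube meets $\{\delta\ge\delta_0\}$ for some $\delta_0=\delta_0(\eta)>0$, and that set is compact modulo $g$. We may therefore apply the Alexander trick simultaneously and $g$-equivariantly in all these balls. This isotopy removes the remaining parts of $\hat\varphi$. ∎

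### 5.2. Vanishing of the invariant

**Proposition 5.2.** *Let $\omega$ be a $\Gamma$-invariant symplectic form on $\mathbb B$ taming $J_0$. If $\varphi$ is a symplectomorphism commuting with $\Gamma$, then $W_n(\hat\varphi)=0$ for all $n\ge3$.*

*Proof.* The manifold $\mathbb B/\langle g\rangle$ is an open subset of the elliptic ruled surface
$$Z=(\mathbb C\times\mathbb{CP}^1)/\langle g,\ \zeta\mapsto\zeta+2\pi i\rangle .$$
Let $D=\{w=\infty\}$. We will find a ruling of $Z$ whose spheres $\hat\varphi$ maps to sets on which $\operatorname{Re}\zeta$ is almost constant. Below, $\epsilon>0$ is small. The positive constants $c,C$ are independent of $\epsilon$ and of the sphere considered.

**Step 1: a symplectic form on $Z$.** By cocompactness, $\omega$ is bounded and uniformly tames $J_0$ in the Bergman metric. Geodesic retraction onto the axis of $g$ contracts exponentially. Its homotopy formula gives a $g$-invariant primitive $\lambda$ of $\omega$ with $\|\lambda\|\le C$, as in [Gr].

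Let $\chi(s)$ equal 0 for $s\le\frac14$ and 1 for $s\ge\frac12$. Choose a smooth nonincreasing function $\psi$ on $(0,\infty)$ such that:

* $\psi$ is constant on $[1,\infty)$, and is a convex function of $-\log s$ on $[\frac12,\infty)$;
* $\psi=-\log s$ on $[\frac14,\frac12]$;
* $\psi$ is convex on $(0,\frac14]$, and is affine with slope $-c_1<0$ on $(0,\frac18]$.

On $\mathbb B$, put
$$\omega_\epsilon=d\big(\chi(\delta/\epsilon)\lambda\big)+K\,dd^c\psi(\delta/\epsilon).$$
The first term is uniformly bounded, by (3). The second is semipositive, is positive where $\delta\le\epsilon/2$, and equals $K$ times the Bergman form where $\chi$ varies. So for a fixed large $K$, the form $\omega_\epsilon$ tames $J_0$.

It equals $\omega$ on $\{\delta\ge\epsilon\}$ and $(c_1K/\epsilon)\,dd^c(-\delta)$ on $\{\delta\le\epsilon/8\}$. The form $dd^c(-\delta)$ is the sum of an area form in $\zeta$ and a rotation-invariant area form in $w$. On $\{\delta\ge\epsilon/16\}$ it therefore agrees with a locally product Kähler form on $Z$ whose fibre area is independent of $\epsilon$. Use $c_1K/\epsilon$ times that Kähler form to extend $\omega_\epsilon$ from $\{\delta\ge\epsilon/16\}$ to $Z$.

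The result is a symplectic form $\omega_\epsilon$ taming $J_0$ and equal to $\omega$ on $\{\delta\ge\epsilon\}$. Computing on a fibre that misses $\mathbb B$ shows that the fibre class has area at most $C/\epsilon$.

**Step 2: an almost complex structure.** Choose a smooth path $J^t$ of $\Gamma$-invariant $\omega$-tame structures from $J_0$ to $\varphi^*J_0$. Choose a smooth equivariant homotopy $\varphi_t$ from the identity to $\varphi$. Let $\tau$ be a fixed cutoff function of $\delta/\epsilon$, equal to 0 for $\delta\le\epsilon$ and to 1 for $\delta\ge2\epsilon$. Put
$$J_\epsilon(p)=J^{\tau(p)}(p),\qquad\Psi(p)=\varphi_{\tau(p)}(p),$$
extended outside $\mathbb B$ by $J_0$ and by the identity.

The structure $J_\epsilon$ descends to $Z$ and is $\omega_\epsilon$-tame. The map $\Psi$ is $(J_\epsilon,J_0)$-holomorphic off the shell $S=\{\epsilon\le\delta\le2\epsilon\}$. By (3) and cocompactness, $\|d\Psi\|\le C$ and $\Psi(S)\subset\{0<\delta\le C\epsilon\}$.

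Theorem R gives a ruling by $J_\epsilon$-spheres. The standard fibres missing $\mathbb B/\langle g\rangle$ belong to it. Every other sphere therefore lifts to a sphere $\mathcal U\subset\{|\operatorname{Im}\zeta|<\pi/2\}\times\mathbb{CP}^1$. It meets $\{w=\infty\}$ once, transversely, at a point $(\zeta_\infty,\infty)$. By uniform tameness, its Bergman area satisfies
$$\operatorname{Area}\big(\mathcal U\cap\{\delta\ge\epsilon\}\big)\le C/\epsilon.\tag{4}$$

**Claim.** *For each small $\eta>0$ and all sufficiently small $\epsilon$, every such sphere satisfies*
$$|\operatorname{Re}(\zeta-\zeta_\infty)|\le4\eta\quad\text{on }\hat\varphi(\mathcal U).$$

Steps 3–5 prove the claim.

**Step 3: points away from $\mathbb B$.** Let $q\in\mathcal U\cap\mathbb C^2$ have Euclidean distance at least $d>0$ from $\mathbb B$. By convexity and invariance under real translations, there is a functional $\Lambda=i\alpha\zeta+\beta w$ of unit norm, with $\alpha$ real, such that
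$$\operatorname{Re}(\Lambda(q)-\Lambda)\ge d\quad\text{on }\mathbb B.$$
We have $\beta\ne0$, because $|\operatorname{Im}\zeta(q)|<\pi/2$.

The map $\Lambda\circ\Psi-\Lambda(q):\mathcal U\to\mathbb{CP}^1$ is holomorphic near its zeros and poles. It has exactly one pole, which is simple. By degree, $q$ is its only zero, and that zero is simple. Apply Stokes' theorem to the pullback of $\zeta\,d\Lambda/(\Lambda-\Lambda(q))$:
$$2\pi|\zeta(q)-\zeta_\infty|=\Big|\int_{\mathcal U}\Psi^*\frac{\beta\,d\zeta\wedge dw}{\Lambda-\Lambda(q)}\Big|.$$
A $(2,0)$-form vanishes on a holomorphic curve, so only $\mathcal U\cap S$ contributes. By (3) and (4),
$$|\zeta(q)-\zeta_\infty|\le C\epsilon^{3/2}\epsilon^{-1}/d=C\sqrt\epsilon/d.\tag{5}$$

**Step 4: points with $\delta<\epsilon$.** We show that, for small $\epsilon$,
$$|\zeta(q)-\zeta_\infty|\le2\eta\qquad\text{for all }q\in\mathcal U\setminus\{\delta\ge\epsilon\}.\tag{6}$$
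By (5), we may assume that $q$ lies in a small fixed neighbourhood of $\mathbb B$. For a fixed small $c$, the function $\rho_q(p)=\rho(p)-c|p-q|^2$ is then strictly plurisubharmonic on $\{|p-q|\le\eta\}$.

Consider the compact set
$$\{p\in\mathcal U:|p-q|\le\eta,\ \rho_q(p)\ge\rho(q)\}.$$
It contains $q$ and lies in $\{\delta<\epsilon\}$, where $\mathcal U$ is $J_0$-holomorphic. By the maximum principle, the maximum of $\rho_q$ on this set is attained at a point $p$ with $|p-q|=\eta$. Thus $\rho(p)\ge e^{-\epsilon}+c\eta^2$.

Since $\rho\le1$ on $\mathbb B$, for small $\epsilon$ the distance from $p$ to $\mathbb B$ is at least some $d(\eta)>0$. Applying (5) to $p$ proves (6).

**Step 5: the interior.** Let $\Sigma=\varphi(\mathcal U\cap\mathbb B)$. This is a properly embedded surface in $\mathbb B$ on which $\omega\ge c\,dA$, where $dA$ is Bergman area. It is $J_0$-holomorphic wherever $\delta>C\epsilon$.

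For either choice of sign, put
$$\phi=\max\big(\pm\operatorname{Re}(\zeta-\zeta_\infty)-3\eta,\ 0\big).$$
The map $\varphi$ moves points with $\delta<\epsilon$ a Euclidean distance $O(\sqrt\epsilon)$. So by (6), for small $\epsilon$, the support of $\phi|_\Sigma$ lies in $\varphi(\mathcal U\cap\{\delta\ge\epsilon\})$. This set is compact and has area at most $C/\epsilon$.

Since $\operatorname{Re}\zeta$ is pluriharmonic, Stokes' theorem gives
$$0=\int_\Sigma dd^c(\phi^4)=12\int_\Sigma\phi^2\,d\phi\wedge d^c\phi .$$
On the holomorphic part of $\Sigma$, the form $d\phi\wedge d^c\phi$ is a fixed positive multiple of $\|d(\phi|_\Sigma)\|^2dA$. On the rest, both are bounded by $C\epsilon\,dA$, by (3). Hence
$$\int_\Sigma\phi^2\|d(\phi|_\Sigma)\|^2dA\le C\epsilon\int_\Sigma\phi^2dA.\tag{7}$$

Using the bounded primitive $\lambda$, we also have
$$c\int_\Sigma\phi^4dA\le\int_\Sigma\phi^4\omega=-4\int_\Sigma\phi^3d\phi\wedge\lambda\le C\Big(\int_\Sigma\phi^4dA\Big)^{1/2}\Big(\int_\Sigma\phi^2\|d(\phi|_\Sigma)\|^2dA\Big)^{1/2}.$$
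Combine this with (7), the Cauchy–Schwarz inequality and the area bound:
$$\int_\Sigma\phi^4dA\le C\epsilon\int_\Sigma\phi^2dA\le C\sqrt\epsilon\,\Big(\int_\Sigma\phi^4dA\Big)^{1/2}.$$
Therefore $\int_\Sigma\phi^4dA\le C\epsilon$.

Suppose $\phi(p)\ge\eta$ at some $p\in\Sigma$. By (3), $\phi\ge\eta/2$ on a Bergman ball of radius $c\eta$ about $p$. The monotonicity lemma for uniformly tame structures in bounded geometry [Si] says that a proper holomorphic curve through the centre of a ball of small radius $r$ has area at least $cr^2$ in it. This gives $\int_\Sigma\phi^4dA\ge c\eta^6$, which is impossible for small $\epsilon$. Together with (6), this proves the claim.

**Step 6: conclusion.** Fix a small $\eta<\ell/10$ and an $\epsilon$ for which the claim holds. The structures $J^{s\tau}$, $s\in[0,1]$, are $\omega_\epsilon$-tame and equal $J_0$ near $D$. Theorem R gives a smooth family of projections $q_s:Z\to D$ along their spheres. Here $q_0$ is the standard projection, and $q_s|_D=\mathrm{id}$.

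Near $D$, the difference $q_s-q_0$ is a complex-valued function vanishing on $D$. Both it and its derivatives in the $\zeta$-directions are small there. Cut it off by a function of $|w|$ in a sufficiently small neighbourhood of $D$. This gives submersions $q'_s$ equal to $q_0$ near $D$, and the claim remains true for the fibres of $q_1'$.

Integrate vector fields $Y_s$ that vanish near $D$ and satisfy $dq_s'(Y_s)=-\partial_sq_s'$. We obtain a compactly supported isotopy $\kappa_s$ of $Z\setminus D\cong T^2\times\mathbb R^2$, with $\kappa_0=\mathrm{id}$ and $q_s'\circ\kappa_s=q_0$.

Regard $\hat\varphi$ as a homeomorphism of $Z\setminus D$. Let $G_s$ be the lift of $\hat\varphi\circ\kappa_s$ to $\mathbb R^4$ that is the identity for large $|w|$. Choose $v$ tangent to the standard fibres, and consider
$$(Z\setminus D)\times(0,\infty)\to\mathbb R^4\setminus\{e,ne\},\qquad(x,\sigma)\mapsto G_s(x+\sigma v)-G_s(x).$$
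As in §2, the preimages of $R_1$ and $R_n$ under this homotopy are compact.

At $s=0$ they are the preimages defining $W_n(\hat\varphi)$. They lie in the region $\{|\operatorname{Im}\zeta|<\pi\}$ and bound there, so their linking number is $W_n(\hat\varphi)$.

At $s=1$, the $e$-component of the map has absolute value at most $8\eta/\ell<1$. Both preimages are therefore empty. By (L1), $W_n(\hat\varphi)=0$. ∎

## 6. Proofs of the main results

**Proof of Theorem 1.1.** Choose disjoint balls $D_m\subset\operatorname{int}D^3$ for $m\ge3$. Take $f_m$ supported in $S^1\times D_m$ from Proposition 3.1. These diffeomorphisms commute, and
$$W_n\Big(\prod_mf_m^{k_m}\Big)=k_nW_n(f_n),\qquad W_n(f_n)\neq0 .$$
So they generate a copy of $\mathbb Z^\infty$, and every nontrivial element has some $W_n\ne0$.

Let $\mathcal A$ be its image under $\iota_*$, where $\iota$ comes from Proposition 4.2 in case (A) and from Lemma 5.1 in case (B). No nontrivial element of $\mathcal A$ is topologically isotopic to a symplectomorphism. In case (A) this is Proposition 4.2. In case (B), such an isotopy would lift to $\mathbb B$ and extend to an isotopy in $\mathcal G$, contradicting Lemma 5.1 and Proposition 5.2.

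Finally, suppose that $f,f'\in\mathcal A$ and that $f^*\omega$ and $f'^*\omega$ lie in one component of $\mathcal S_{[\omega]}$. Moser's argument gives a diffeomorphism $\chi$ isotopic to the identity with $\chi^*f^*\omega=f'^*\omega$. Then $f\chi f'^{-1}$ is a symplectomorphism isotopic to $ff'^{-1}$. Hence $f=f'$. ∎

**Proof of Corollary 1.2.** (1) A Kähler form tames the complex structure and is positive on holomorphic fibres. So (A) or (B) applies.

(2) A fake projective plane is a ball quotient with $b_2=1$. Every nonzero class is a real multiple of a Kähler class. Any path of symplectic forms with cohomologous endpoints can be rescaled to have constant class.

(3) Friedl and Vidussi [FV1, FV2] proved that every symplectic class on $S^1\times Y$ has an $S^1$-invariant symplectic representative. Write it as $d\theta\wedge\alpha+\beta$, where $\alpha,\beta$ are closed forms on $Y$ and $\alpha\wedge\beta$ vanishes nowhere.

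Approximate $\alpha$ by a closed form $\alpha'$ with rational periods such that $\alpha'\wedge\beta$ still vanishes nowhere. A multiple of $\alpha'$ defines a fibration $Y\to S^1$ with connected fibres. The induced bundle $S^1\times Y\to T^2$ has symplectic fibres. If their genus is positive, (A) applies. Otherwise $X=T^2\times S^2$, which is covered by [LWXZ, Theorem 1.5]. ∎
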